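\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Toeplitz determinants with any number of merging singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the large $n$ asymptotics of $n\times n$ Toeplitz determinants with any fixed number of
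Fisher--Hartwig singularities with complex parameters, uniformly in the positions of the
singularities. The merging is described by a function $\tau$, which we express as a Fredholm
determinant. For two singularities it reduces to the Painlev\'e V expression of Claeys and
Krasovsky. For positive symbols the relative error is $O(1/n)$, which is optimal. The previous
uniform formula for more than two singularities, due to Fahs, gave the determinant up to a bounded
factor. For complex symbols we need neither an exceptional set nor a nondegeneracy condition, and a
Basor--Tracy formula for clusters of singularities covers all values of the jump parameters. As an
application, we obtain the second term in Dyson's asymptotics for the zero-momentum occupation
number of impenetrable bosons.
\end{abstract}

\tableofcontents

\section{Introduction}

Let
\[
D_n(f)=\det T_n(f),\qquad T_n(f)=(f_{j-k})_{j,k=0}^{n-1},\qquad
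f_k=\frac1{2\pi}\int_{-\pi}^{\pi}f(e^{i\theta})e^{-ik\theta}d\theta,
\]
where the symbol has $m$ Fisher--Hartwig (FH) singularities at the points $z_j=e^{i\theta_j}$:
\begin{equation}\label{symbol}
f(z)=e^{V(z)}\prod_{j=1}^m\Big(1-\frac z{z_j}\Big)^{a_j}\Big(1-\frac{z_j}z\Big)^{b_j},
\qquad a_j=\al_j+\bt_j,\quad b_j=\al_j-\bt_j .
\end{equation}
All powers are principal. Thus the $j$th factor equals
$|z-z_j|^{2\al_j}e^{i\bt_j(\theta-\theta_j-\pi)}$ for $z=e^{i\theta}$, $0<\theta-\theta_j<2\pi$.
The function $V$ is complex-valued and $C^\infty$ on the unit circle. We write
\[
V_+(z)=\sum_{k\ge1}V_kz^k,\qquad V_-(z)=\sum_{k\ge1}V_{-k}z^{-k},\qquad
E_n(V)=\exp\Big(nV_0+\sum_{k\ge1}kV_kV_{-k}\Big).
\]

Suppose first that the $z_j$ are fixed and distinct, $\Re\al_j>-1/2$, $|\Re(\bt_j-\bt_l)|<1$, and
no $a_j$ or $b_j$ is a negative integer. Then, with Barnes' function $G$,
\begin{equation}\label{FH}
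D_n(f)\sim E_n(V)\prod_{j}n^{a_jb_j}e^{-b_jV_+(z_j)-a_jV_-(z_j)}
\frac{G(1+a_j)G(1+b_j)}{G(1+a_j+b_j)}\prod_{j\ne l}\Big(1-\frac{z_l}{z_j}\Big)^{-a_jb_l},
\end{equation}
see \cite{W,BS,E}. For general $\bt_j$ one has to add several such terms, as conjectured by Basor
and Tracy \cite{BT} and proved by Deift, Its and Krasovsky \cite{DIK}.

Formula \eqref{FH} fails when singularities come within distance $O(1/n)$ of each other. For $m=2$
and analytic $V$, Claeys and Krasovsky \cite[Theorems 1.5 and 1.8]{CK} found a formula which holds
through the collision and involves a Painlev\'e V transcendent. For complex parameters they assume
$|\Re(\bt_1-\bt_2)|<1$ and a nondegeneracy condition, and they exclude a neighborhood of a finite
set of values of $n(\theta_1-\theta_2)$. They treat the case $|\Re(\bt_1-\bt_2)|=1$ separately.
Forkel and Keating \cite{FK} extended the analysis to two conjugate merging pairs.

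For general $m$ and positive symbols, Fahs \cite{F} determined $\ln D_n(f)$ up to an error $O(1)$
which is uniform in the positions. More precise results are known in particular regimes. The limit
in which all distances are $O(1/n)$ was studied in \cite{JMMS} for $\al_j=1/2$, $\bt_j=0$. For
positive root singularities, Assiotis and Najnudel \cite{AN} describe it through a stochastic zeta
function. Keating and Wong \cite{KW} extended \eqref{FH} to slowly merging root singularities.
Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} prove it for a range of real root exponents,
with an error which is a negative power of $n\min|z_j-z_l|$, and for positive exponents they match
it with the microscopic limit. They treat jumps with $\Re\bt_j\neq0$ only for small $\Re\bt_j$. The
papers \cite{AN,CMNN} cover all circular beta ensembles, which we do not consider. Bradinoff and
Duits \cite{BD} bound the cumulants uniformly for a wider class of symbols.

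Here we obtain asymptotics with a vanishing error for all $m$, all positions, and complex
parameters.

\subsubsection*{Statement of results}

Let $\cD$ be the set of $(\al,\bt)\in\mathbb C^{2m}$ such that
\begin{equation}\label{integr}
\Re\sum_{j\in I}\al_j>-\frac12\qquad\text{for every nonempty } I\subset\{1,\dots,m\}.
\end{equation}
This says that $f$ stays integrable however the points merge. For $m=2$ it is the condition used in
\cite{CK}. The $z_j$ are allowed to coincide. We choose their arguments so that
\[
t:=\max_{j,l}|\theta_j-\theta_l|\le2\pi(1-1/m),
\]
which is achieved by cutting the circle in the longest gap. Put $A=\sum a_j$, $B=\sum b_j$,
$\jb x=1+|x|$, and
\[
h(\theta)=\frac{1-e^{i\theta}}{-i\theta},\qquad
\ln h(\theta)=\frac{i\theta}2+\ln\frac{\sin(\theta/2)}{\theta/2},\qquad|\theta|<2\pi .
\]
Our formulas involve an elementary prefactor $P_n$ and a scale function $\cS$ on $\R^m$:
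\begin{align}
P_n&=E_n(V)\,n^{AB}\prod_je^{-b_jV_+(z_j)-a_jV_-(z_j)}\prod_{j\ne l}h(\theta_l-\theta_j)^{-a_jb_l},
\label{Pn}\\
\cS(x)&=\prod_{j<l}\jb{x_j-x_l}^{-2\Re(\al_j\al_l-\bt_j\bt_l)}.\label{scale}
\end{align}
We write $n\boldsymbol\theta=(n\theta_1,\dots,n\theta_m)$. \emph{All estimates are uniform in the
positions, in $(\al,\bt)$ on compact subsets of the stated domain, and in $V$ on bounded subsets of
$C^\infty$.}

We begin with the transition function.

\begin{theorem}\label{thm:tau}
Let $(\al,\bt)\in\cD$ and $x\in\R^m$, and take $V=0$, $\theta_j=x_j/n$ in \eqref{symbol}. The limit
\[
\tau(x)=\tau(x;\al,\bt)=\lim_{n\to\infty}n^{-AB}D_n(f)
\]
exists. It is holomorphic in $(\al,\bt)$, continuous in $x$, and depends only on the differences
$x_j-x_l$. It is given by the Fredholm determinant formula \eqref{tau} below. If
$\al_j,i\bt_j\in\R$ for all $j$, then $C^{-1}\cS(x)\le\tau(x)\le C\cS(x)$ on $\R^m$.
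\end{theorem}

\begin{remark}\label{rem:values}
If $V=0$ and all the points coincide, the exact formula of \cite{BS} reads
\begin{equation}\label{exact}
D_n(f)=\frac{G(1+A)G(1+B)}{G(1+A+B)}\cdot\frac{G(1+n)G(1+n+A+B)}{G(1+n+A)G(1+n+B)} .
\end{equation}
The second fraction is $n^{AB}\big(1+\frac{AB(A+B)}{2n}+O(n^{-2})\big)$, so $\tau(0)$ is the first
fraction. For $m=2$, comparison with \cite[Theorem 1.8]{CK} gives, wherever that theorem applies,
\[
\tau(y,0)=\tau(0,0)\exp\Big(\frac{iy}2(\bt_2-\bt_1)+\int_0^{-iy}\frac{\sigma(s)-\sigma(0)}s\,ds\Big),
\qquad y>0,
\]
where $\sigma$ is the Painlev\'e V transcendent of \cite{CK}. Our proofs do not use \cite{CK}, and
we do not derive differential equations for $\tau$ when $m\ge3$.
\end{remark}

The asymptotics are simplest for positive symbols.

\begin{theorem}\label{thm:pos}
Let $(\al,\bt)\in\cD$ with $\al_j,i\bt_j\in\R$, and let $V$ be real. Then, as $n\to\infty$,
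uniformly in all positions of the singularities,
\[
\ln D_n(f)=\ln P_n+\ln\tau(n\boldsymbol\theta)+O(1/n).
\]
\end{theorem}

By \eqref{exact}, the order of the error cannot be improved. Replacing $\tau$ by $\cS$ gives the
theorem of Fahs.

A complex symbol has many representations \eqref{symbol}. If $k\in\Z^m$ and $\sum k_j=0$, replacing
$\bt$ by $\bt+k$ multiplies $f$ by the constant $\prod z_j^{-k_j}$. The appropriate representation
depends on the positions. Set
\[
\mu_j=\prod_{i=1}^m\jb{x_j-x_i}^{\Re\bt_i}.
\]
We say that $\bt$ is \emph{$\nu$-balanced at $x$} if
\begin{equation}\label{bal}
\mu_j/\mu_l\le C_0\jb{x_j-x_l}^{\nu}\qquad\text{for all }j,l.
\end{equation}
Here $C_0$ is a fixed constant, on which the error terms may depend. Write
$\bt(I)=\sum_{j\in I}\bt_j$ and
\[
\nu(\bt)=\max\{|\Re(\bt(I)-\bt(J))|:\ I,J\text{ nonempty and disjoint}\},
\]
with $\nu(\bt)=0$ if $m=1$. For $m=2$ this is the seminorm $|||\bt|||$ of \cite{CK}.

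\begin{lemma}\label{lem:bal}
(a) Every $\bt$ is $\nu(\bt)$-balanced at every $x$.

(b) For every $\bt$ and $x$ there is $k\in\Z^m$ with $\sum k_j=0$ such that $\bt+k$ is $1$-balanced
at $x$.

In both parts $C_0$, and in (b) also $|k|$, is bounded in terms of $m$ and $\max|\bt_j|$.
\end{lemma}

\begin{theorem}\label{thm:main}
Let $(\al,\bt)\in\cD$ and $0\le\nu\le1$, and let $\bt$ be $\nu$-balanced at $n\boldsymbol\theta$.
Then $\tau(n\boldsymbol\theta)=O(\cS(n\boldsymbol\theta))$, and as $n\to\infty$,
\begin{equation}\label{main}
D_n(f)=P_n\Big[\tau(n\boldsymbol\theta)+O\big(\ep_n\,\cS(n\boldsymbol\theta)\big)\Big],\qquad
\ep_n=\frac{1+\jb{nt}^{2\nu-1}}n .
\end{equation}
In particular, if $\nu(\bt)<1$, then \eqref{main} holds for all positions, with
$\ep_n=O(n^{-1}+n^{-2+2\nu(\bt)})$.
\end{theorem}

\begin{remark}
Already for $m=2$ this improves \cite[Theorem 1.8]{CK}. There is no exceptional set and no
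nondegeneracy condition, and $V$ need not be analytic. The error in \cite[Section 8]{CK} is at best
$O(n^{-1+\nu(\bt)})$, whereas here it is $O(1/n)$ for $\nu(\bt)\le1/2$. Note that our errors are
measured against $\cS$. Where $|\tau|$ is smaller than $\ep_n\cS$, for instance at a zero of $\tau$,
\eqref{main} is only an upper bound.
\end{remark}

By Lemma \ref{lem:bal}(b), Theorem \ref{thm:main} applies to every $\bt$ after a shift, with
$\ep_n=O(t+1/n)$. The term $t$ is needed, as the example
$D_n\big((1-z/z_1)(1-z_2/z)\big)=\sum_{k=0}^n(z_2/z_1)^k$ shows. The next theorem covers general
$\bt$ when $t$ does not tend to zero.

Let $\{I_c\}_{c\in\cC}$ be a partition of $\{1,\dots,m\}$ into at least two clusters. Mark an index
$j_c$ in each $I_c$, and put $\zeta_c=z_{j_c}$, $A_c=\sum_{j\in I_c}a_j$, $B_c=\sum_{j\in I_c}b_j$.
For $k\in\Z^{\cC}$ with $\sum k_c=0$, let $A_c^k=A_c+k_c$, $B_c^k=B_c-k_c$, and
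\begin{equation}\label{Wk}
W_k=E_n(V)\prod_c\zeta_c^{nk_c}\,n^{A^k_cB^k_c}\,e^{-B^k_cV_+(\zeta_c)-A^k_cV_-(\zeta_c)}
\prod_{c\ne d}\Big(1-\frac{\zeta_d}{\zeta_c}\Big)^{-A^k_cB^k_d}.
\end{equation}
Let $\tau_c(k_c)$ be the value of $\tau$ for the points $n\theta_j$ and the parameters
$\al_j,\bt_j$, $j\in I_c$, with $\bt_{j_c}$ replaced by $\bt_{j_c}+k_c$.

\begin{theorem}\label{thm:BT}
Assume \eqref{integr} for the subsets of each cluster, and let $\bt$ be $1$-balanced at
$n\boldsymbol\theta$. Fix $R>0$. Suppose that $n|\theta_j-\theta_{j_c}|\le R$ for $j\in I_c$, and
that $\Delta=\min_{c\ne d}n|\theta_{j_c}-\theta_{j_d}|$ is sufficiently large. Then
\begin{equation}\label{BT}
D_n(f)=\sum_{\substack{k\in\{-1,0,1\}^{\cC}\\ \sum k_c=0}}W_k\prod_c\tau_c(k_c)
+O\Big(\frac{|W_0|}{\Delta}\Big).
\end{equation}
Here $|W_0|\asymp|P_n|\,\cS(n\boldsymbol\theta)$, and $W_k=O(|W_0|)$ for each term of the sum.
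\end{theorem}

\begin{remark}
If every cluster is a single point, \eqref{BT} is the Basor--Tracy formula for all $\Re\al_j>-1/2$,
with a uniform error of order $1/(n\min|z_j-z_l|)$. Compare \cite[Theorems 1.11 and 1.12]{CK} for
$m=2$.

Together, the two theorems cover every regime. Any sequence of configurations has a subsequence along
which each $n|\theta_j-\theta_l|$ converges in $[0,\infty]$ and the shift in Lemma \ref{lem:bal}(b)
is constant. The finite limits define clusters. Theorem \ref{thm:BT}, or Theorem \ref{thm:main} if
there is only one cluster, then gives $D_n(f)$ up to $o(|P_n|\cS)$ in the balanced representation,
for every $(\al,\bt)\in\cD$.
\end{remark}

\subsubsection*{Applications}

Let $f_\theta(z)=|z-1|^{2\al}|z-e^{i\theta}|^{2\al}$ and
$\mathcal M_n(\al)=\frac1\pi\int_0^\pi D_n(f_\theta)\,d\theta$. This is the second moment of the
circle average of $|\det(z-U)|^{2\al}$ for a Haar unitary $n\times n$ matrix $U$. Its leading term
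was found in \cite[Theorem 1.15]{CK}, and a second term at $2\al^2=1$ in \cite{CMNN}. The size of
the error in Theorem \ref{thm:pos} lets us find the second term for $2\al^2<1$.

\begin{corollary}
Let $0<\al<1/\sqrt2$ and $C_\al=G(1+\al)^4/G(1+2\al)^2$, and let $\tau$ have the parameters
$\al_1=\al_2=\al$, $\bt_1=\bt_2=0$. Then
\[
\mathcal M_n(\al)=C_\al\frac{\Gamma(1-2\al^2)}{\Gamma(1-\al^2)^2}\,n^{2\al^2}+c_\al n^{4\al^2-1}
+O(n^{2\al^2-1}),\qquad
c_\al=\frac1\pi\int_0^\infty\big(\tau(x,0)-C_\al x^{-2\al^2}\big)dx .
\]
\end{corollary}

\begin{proof}
Put $s(\theta)=|h(\theta)|^{-2\al^2}=1+O(\theta^2)$. By Theorem \ref{thm:pos},
\[
\mathcal M_n(\al)=\frac{n^{4\al^2-1}}\pi\int_0^{\pi n}s(x/n)\tau(x,0)\,dx\,\big(1+O(1/n)\big).
\]
Write $\tau(x,0)=C_\al x^{-2\al^2}+\delta(x)$. Letting $n\to\infty$ in \eqref{BT} with
$\theta_1=x/n$, $\theta_2=0$ shows that $\delta(x)=O(x^{-1-2\al^2})$ for large $x$. The first
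summand contributes $C_\al n^{2\al^2}\frac1\pi\int_0^\pi|1-e^{i\theta}|^{-2\al^2}d\theta$, which is
the leading term. For the second,
$\int_0^{\pi n}s(x/n)\delta(x)dx=\pi c_\al+O(n^{-2\al^2})$.
\end{proof}

The zero-momentum occupation number in the ground state of $n$ impenetrable bosons on a ring is
$\rho_0=\mathcal M_{n-1}(1/2)$, see \cite[Section 1]{CK}. Therefore
\[
\rho_0=\frac{\sqrt\pi\,G(3/2)^4}{\Gamma(3/4)^2}\sqrt n+c_{1/2}+O(n^{-1/2}).
\]
The first term is Dyson's conjecture, proved in \cite{CK}. A constant second term appears in the
numerical fits of \cite{FFGW}. By Remark \ref{rem:values}, $c_{1/2}$ is expressed through
Painlev\'e V.

\subsubsection*{Outline}

We compare $f$ with a Bernstein--Szeg\H o weight $w(z)=1/(p(z)q(1/z))$, where $p$ and $q$ are
polynomials of degree at most $n$. Both $D_n(w)$ and $T_n(w)^{-1}$ are known exactly, so
$D_n(f)/D_n(w)$ is an explicit Fredholm determinant (Section \ref{sec:id}). In Section
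\ref{sec:model} we construct factors of $p$ and $q$, one for each singularity, such that $f/w-1$
decays rapidly beyond distance $1/n$ from the singularities. Lemma \ref{lem:bal} is proved in
Section \ref{sec:bal}. For balanced parameters the Fredholm series converges uniformly and can be
compared term by term with its scaling limit. This gives Theorems \ref{thm:tau}, \ref{thm:pos} and
\ref{thm:main} in Section \ref{sec:as}, and Theorem \ref{thm:BT} in Section \ref{sec:BT}. The
matrix $T_n(f)$ is never inverted, which is why no exceptional set occurs.

The formulas for Bernstein--Szeg\H o weights are classical \cite[Chapter XI]{S}. Regularized symbols
were used by Basor and Widom \cite{BW} to compare Toeplitz and Wiener--Hopf determinants. The idea
of splitting a singularity into a smooth part and a localized part, and of decoupling the localized
parts through Fredholm determinants, appears in the work of Bourgade and Falconet \cite{BF} on
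positive symbols with separated singularities.

\section{Bernstein--Szeg\H o weights and a determinant identity}\label{sec:id}

\subsection{Fredholm series}

For a kernel $K$ and a function $v$ on a measure space, set
\[
F(K,v)=\sum_{k\ge0}\frac1{k!}\int\det[K(y_i,y_j)]_{i,j=1}^k\prod_{i=1}^kv(y_i)\,dy_i .
\]
This is unchanged under a conjugation $K(y,y')\mapsto\gamma(y)K(y,y')/\gamma(y')$.

\begin{lemma}\label{lem:had}
Let $U\ge1$ be a function. Suppose that $|K|,|\tilde K|\le C_1U(y)U(y')$ and
$\int(|v|+|\tilde v|)U^2\le C_1$. Then, with $C$ depending only on $C_1$, we have $|F(K,v)|\le C$
and
\[
|F(K,v)-F(\tilde K,\tilde v)|\le C\sup_{y,y'}\frac{|K(y,y')-\tilde K(y,y')|}{U(y)U(y')}
+C\int|v-\tilde v|U^2 .
\]
\end{lemma}

\begin{proof}
By Hadamard's inequality, the $k\times k$ determinant is at most $(C_1\sqrt k)^k\prod U(y_i)^2$ in
modulus. For the difference, replace the rows and the factors $v(y_i)$ one at a time, and apply the
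same inequality to each of the $2k$ terms. The series $\sum_kk(C_1^2\sqrt k)^k/k!$ converges.
\end{proof}

\subsection{The identity}

\begin{proposition}\label{prop:id}
Let $p,q$ be polynomials of degree at most $n$, with $p(0)=q(0)=1$ and no zeros in $|z|\le1$. For
$|y|\le\pi n$ and $z=e^{iy/n}$, put
\begin{gather*}
g_n(y)=f(z)p(z)q(1/z),\qquad \Phi_n(y)=\frac y2+\frac{\ln q(1/z)-\ln p(z)}{2i},\\
K_n(y,y')=\frac{\sin(\Phi_n(y)-\Phi_n(y'))}{2\pi n\sin\frac{y-y'}{2n}} .
\end{gather*}
Then, for any integrable $f$,
\begin{equation}\label{id}
D_n(f)=\exp\Big(\sum_{k\ge1}k(\ln p)_k(\ln q)_k\Big)\,F(K_n,g_n-1),
\end{equation}
where the series $F$ is taken over $(-\pi n,\pi n)$.
\end{proposition}

\begin{proof}
Let $w(z)=1/(p(z)q(1/z))$ and
\begin{equation}\label{CD}
\mathcal K(z,\zeta)=\frac{p(z)q(1/\zeta)-(z/\zeta)^nq(1/z)p(\zeta)}{1-z/\zeta}.
\end{equation}
This is a polynomial of degree less than $n$ in each of $z$ and $1/\zeta$. For a polynomial $\psi$
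of degree less than $n$ and $|z|<1$,
\[
\oint\mathcal K(z,\zeta)w(\zeta)\psi(\zeta)\frac{d\zeta}{2\pi i\zeta}
=p(z)\oint\frac{\psi(\zeta)}{p(\zeta)}\frac{d\zeta}{2\pi i(\zeta-z)}
-z^nq(1/z)\oint\frac{\zeta^{-n}\psi(\zeta)}{q(1/\zeta)}\frac{d\zeta}{2\pi i(\zeta-z)}=\psi(z),
\]
because the last integrand is analytic in $|\zeta|\ge1$ and is $O(\zeta^{-2})$. So the matrix of
coefficients of $\mathcal K$ is $T_n(w)^{-1}$. By the Cauchy--Binet formula,
\[
D_n(f)/D_n(w)=\det\big(I+T_n(w)^{-1}T_n(f-w)\big)=F(\mathcal K,f-w),
\]
with the measure $d\theta/2\pi$. For $z=e^{iy/n}$ and $\zeta=e^{iy'/n}$,
\[
\mathcal K(z,\zeta)=2\pi n\,w(z)^{-1/2}w(\zeta)^{-1/2}e^{i(n-1)(y-y')/2n}K_n(y,y').
\]
Hence the ratio equals $F(K_n,g_n-1)$.

To compute $D_n(w)$, replace $p(z)$ by $p(sz)$, $0\le s\le1$, and denote the resulting objects by
$w_s$, $\mathcal K_s$. The matrix $T_n(w_0)$ is triangular with unit diagonal. From \eqref{CD},
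\[
\mathcal K_s(z,z)w_s(z)=n-\sum_kk(\ln p)_ks^kz^k-\sum_kk(\ln q)_kz^{-k}.
\]
Therefore
\[
\partial_s\ln D_n(w_s)=-\int_{-\pi}^\pi\mathcal K_s(z,z)w_s(z)\,\partial_s\ln p(sz)\frac{d\theta}{2\pi}
=\sum_kk^2(\ln p)_k(\ln q)_ks^{k-1}.
\]
Integration over $s$ gives \eqref{id}.
\end{proof}

\section{Model functions}\label{sec:model}

In this section $|a|,|b|\le a_*$, where $a_*$ is any fixed bound for the parameters. We write
$O(\jb x^{-\infty})$ for a quantity which is $O(\jb x^{-N})$ for every $N$. Fix a real even
$\chi\in C^\infty(\R)$, supported in $[-1,1]$ and equal to $1$ near $0$. Define the Schwartz
function $\varphi$ by
\[
\int_\R\varphi(v)e^{-iuv}dv=\chi((m+1)u).
\]
Then $\int\varphi=1$, and all higher moments of $\varphi$ vanish.

\subsection{Regularized powers on the line}

For a constant $M\ge1$, which will be fixed shortly, and $x\ne0$, let
\[
r(x)=\int_0^\infty(1-\chi(Mu))e^{iux}\frac{du}u,\qquad\Lambda(x)=-\ln(-ix)-r(x).
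\]
Integration by parts shows that $r$ and its derivatives decay rapidly as $x\to\pm\infty$.
Differentiating in the upper half-plane gives $\Lambda'(x)=i\int_0^\infty\chi(Mu)e^{iux}du$. Thus
$\Lambda$ is entire and $r\in L^1(\R)$. Since $\Lambda(x)+\ln M$ depends only on $x/M$, we have for
real $x$
\begin{equation}\label{Lam}
|\Lambda(x)+\ln(M+|x|)|\le C,\qquad|\Lambda^{(k)}(x)|\le C_k(M+|x|)^{-k}\quad(k\ge1),
\end{equation}
with constants independent of $M$.

Let $\Xi(x,v)=e^{a\Lambda(x-v)-a\Lambda(x)}$. The ratio $(M+|x-v|)/(M+|x|)$ lies between
$\jb v^{-1}$ and $\jb v$, so \eqref{Lam} gives
\begin{equation}\label{Xi}
|\partial_x^i\partial_v^k\Xi(x,v)|\le C(M+|x|)^{-k}\jb v^{C},\qquad C=C(i,k,a_*).
\end{equation}
Set $\Theta_a(x)=\int\Xi(x,v)\varphi(v)dv-1$. Expand $\Xi$ by Taylor's formula at $v=0$ and use the
vanishing moments of $\varphi$. This shows that $\Theta_a$ and its derivatives are
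$O((M+|x|)^{-k})$ for every $k$, uniformly in $M$. \emph{We now fix $M$ so large that
$|\Theta_a|\le1/4$ for all $|a|\le a_*$.} Then $Y_a=\ln(1+\Theta_a)$ is a Schwartz function,
holomorphic in $a$. The function $L_a=a\Lambda+Y_a$ satisfies
\begin{equation}\label{La}
L_a(x)=-a\ln\jb x+O(1),\qquad L_a'(x)=O(\jb x^{-1}),\qquad(-ix)^ae^{L_a(x)}=e^{Y_a(x)-ar(x)} .
\end{equation}
We also put
\[
\widehat Y_a(u)=\frac1{2\pi}\int_\R Y_a(x)e^{-iux}dx,\qquad\gamma_a(u)=a\chi(Mu)+u\widehat Y_a(u).
\]

\subsection{Polynomial counterparts}

\begin{lemma}\label{lem:poly}
For large $n$ there is a polynomial $p_a$ of degree at most $n/(m+1)$, with $p_a(0)=1$ and no zeros
in $|z|\le1$, such that for $|\theta|\le2\pi-\pi/m$ and $x=n\theta$,
\begin{equation}\label{pa}
\ln p_a(e^{i\theta})=a\ln n-a\ln h(\theta)+L_a(x)+O(n^{-1}\jb x^{-\infty}).
\end{equation}
This estimate may be differentiated in $x$. The coefficients of $p_{\bar a}$ are the conjugates of
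those of $p_a$. Moreover, $\widehat Y_a(u)=0$ for $u\le0$, and
\begin{equation}\label{coef}
k(\ln p_a)_k=\gamma_a(k/n)+O\big(kn^{-2}\jb{k/n}^{-\infty}\big),\qquad k\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell(z)=\sum_{k\ge1}\chi(Mk/n)z^k/k$. Comparing Fourier coefficients, we find
\[
-\ln(1-e^{i\theta})-\ell(e^{i\theta})=\sum_{l\in\Z}r(n(\theta+2\pi l)).
\]
Consequently, on compact subsets of $(-2\pi,2\pi)$ and with all derivatives,
\begin{equation}\label{ell}
\eta(\theta):=\ell(e^{i\theta})-\ln n-\Lambda(n\theta)=-\ln h(\theta)+O(n^{-\infty}).
\end{equation}
Define
\[
p_a(e^{i\theta})=\int_\R\exp\big(a\ell(e^{i(\theta-v/n)})\big)\varphi(v)\,dv .
\]
The integral multiplies the $k$th Taylor coefficient of $e^{a\ell}$ by $\chi((m+1)k/n)$. So $p_a$ is
a polynomial of the stated degree, $p_a(0)=1$, and the claim about conjugates holds.

Let $|\theta|\le\pi$. The region $|v|>n$ contributes $O(n^{-\infty})$ to the integrals defining
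$p_a$ and $\Theta_a$, because $\ell=O(\ln n)$ and $\varphi$ decays rapidly. Hence
\begin{gather*}
(p_ae^{-a\ell})(e^{i\theta})-1-\Theta_a(x)=\int_{|v|\le n}J(v)\varphi(v)dv+O(n^{-\infty}),\\
J(v)=\Xi(x,v)\big(e^{a\eta(\theta-v/n)-a\eta(\theta)}-1\big).
\end{gather*}
The last bracket is $O(|v|/n)$, and its $i$th derivative in $v$ is $O(n^{-i})$. Since
$\jb x=O(n)$, \eqref{Xi} gives $|J^{(k)}(v)|\le C_kn^{-1}\jb x^{1-k}\jb v^{C_k}$. Now $J(0)=0$, and
the higher moments of $\varphi$ over $|v|\le n$ are $O(n^{-\infty})$. By Taylor's formula, the
integral is $O(n^{-1}\jb x^{-\infty})$. The same bounds hold after differentiation in $x$.

In particular, $|p_ae^{-a\ell}-1|\le1/2$ on the circle for large $n$, and hence in the disk. Thus
$p_a$ has no zeros there, and $Y_{a,n}=\ln p_a-a\ell$ satisfies
\begin{equation}\label{Yan}
Y_{a,n}(e^{i\theta})=Y_a(x)+O(n^{-1}\jb x^{-\infty}),
\end{equation}
with all $x$-derivatives. This extends to $\pi\le|\theta|\le2\pi-\pi/m$, where both $Y_a(x)$ and, by
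periodicity, $Y_{a,n}$ are $O(n^{-\infty})$. Together with \eqref{ell}, it proves \eqref{pa}.

By \eqref{Yan}, the $i$th $\theta$-derivative of the periodic function
$Y_{a,n}(e^{i\theta})-\sum_lY_a(n(\theta+2\pi l))$ has $L^1$ norm $O(n^{i-2})$. Therefore
\[
(Y_{a,n})_k=n^{-1}\widehat Y_a(k/n)+O(n^{-2}\jb{k/n}^{-\infty}),\qquad k\in\Z .
\]
For $k\ge1$ this gives \eqref{coef}. For $k\le0$ the left side vanishes. Taking
$k=\lfloor un\rfloor$ and $n\to\infty$, we get $\widehat Y_a(u)=0$ for $u\le0$.
\end{proof}

Let $\Omega(u)=(\gamma_a(u)\gamma_b(u)-ab\chi(Mu))/u$ for $u>0$, and $\Omega(u)=0$ for $u\le0$. This
is a Schwartz function, since $\chi^2-\chi$ vanishes near $0$ and $\widehat Y_a,\widehat Y_b$ vanish
for $u\le0$. Define
\begin{equation}\label{Q}
Q_{a,b}(x)=ab\Lambda(x)+\int_\R\Omega(u)e^{iux}du .
\end{equation}
Then $Q_{a,b}(x)=-ab\ln(-ix)+O(\jb x^{-\infty})$ for $|x|\ge1$.

\begin{lemma}\label{lem:const}
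For $|\theta|\le2\pi-\pi/m$,
\[
\sum_{k\ge1}k(\ln p_a)_k(\ln p_b)_ke^{ik\theta}=ab\ln n-ab\ln h(\theta)+Q_{a,b}(n\theta)+O(1/n).
\]
\end{lemma}

\begin{proof}
By \eqref{coef}, the sum is within $O(1/n)$ of
\[
\sum_{k\ge1}\gamma_a(k/n)\gamma_b(k/n)\frac{e^{ik\theta}}k
=ab\,\ell(e^{i\theta})+\frac1n\sum_{k\in\Z}\Omega(k/n)e^{ik\theta}.
\]
Apply \eqref{ell} to the first term. By Poisson summation, the second term is
$\int\Omega(u)e^{iun\theta}du+O(n^{-\infty})$.
\end{proof}

\subsection{The formula for $\tau$}

For $x\in\R^m$ and $y,y'\in\R$, set
\begin{equation}\label{model}
\begin{aligned}
g(y)&=\prod_j(-i(y-x_j))^{a_j}(-i(x_j-y))^{b_j}\,e^{L_{a_j}(y-x_j)+L_{b_j}(x_j-y)},\\
\Phi(y)&=\frac y2+\frac1{2i}\sum_j\big(L_{b_j}(x_j-y)-L_{a_j}(y-x_j)\big),\\
K(y,y')&=\frac{\sin(\Phi(y)-\Phi(y'))}{\pi(y-y')},\qquad
Z=\exp\sum_{j,l=1}^mQ_{a_j,b_l}(x_l-x_j).
\end{aligned}
\end{equation}
Since $a_jb_l+a_lb_j=2(\al_j\al_l-\bt_j\bt_l)$, \eqref{Lam} and \eqref{Q} give $|Z|\asymp\cS(x)$.
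The formula announced in Theorem \ref{thm:tau} is
\begin{equation}\label{tau}
\tau(x)=Z\,F(K,g-1),
\end{equation}
with the series taken over $\R$. We use \eqref{tau} as the definition of $\tau$ until Section
\ref{sec:end}, where we identify it with the limit. This will also show that it does not depend on
$\chi$, $\varphi$ or $M$.

\section{Balanced parameters. Proof of Lemma \ref{lem:bal}}\label{sec:bal}

(a) Let $d=|x_j-x_l|$. We have
\[
\ln\frac{\mu_j}{\mu_l}=\int_0^\infty\sum_i\Re\bt_i
\big(\mathbf 1_{s<|x_i-x_j|}-\mathbf 1_{s<|x_i-x_l|}\big)\frac{ds}{1+s}.
\]
For $s<d/2$ the sets $I=\{i:|x_i-x_l|\le s\}$ and $J=\{i:|x_i-x_j|\le s\}$ are nonempty and
disjoint, and the sum equals $\Re(\bt(I)-\bt(J))$. This range contributes at most
$\nu(\bt)\ln\jb d$. Each bracket is nonzero on an interval of length at most $d$, so the range
$s\ge d/2$ contributes at most $2\sum|\bt_i|$.

\medskip
(b) Let $e_j$ be the unit vectors of $\Z^m$. Directly from \eqref{scale},
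\begin{equation}\label{ratio}
\frac{\cS(x;\bt+e_j-e_l)}{\cS(x;\bt)}=\Big(\frac{\mu_j}{\mu_l\jb{x_j-x_l}}\Big)^2 .
\end{equation}
So we look for a bounded shift at which $\cS$ is locally maximal up to a constant factor.

Order the points so that $x_1\le\dots\le x_m$. Cut $\{1,\dots,m\}$ at the gaps $x_{i+1}-x_i$, one at
a time, in order of decreasing length. This produces a binary tree of index intervals whose leaves
are the singletons. Let $\Pi_s$ be the partition obtained by cutting at all gaps longer than $s$.
Its blocks are nodes of the tree. Among the vectors $c=\Re\bt+k$ with $k\in\Z^m$, $\sum k_j=0$,
choose one which minimizes
\[
\mathcal E(c)=\sum_jc_j^2+\int_0^{x_m-x_1}\sum_{I\in\Pi_s}c(I)^2\frac{ds}{1+s},\qquad
c(I)=\sum_{j\in I}c_j.
\]

We first show that $c$ is bounded. Suppose that a node $I$ has children $I',I''$ with $c(I')\ge2^m$
and $c(I'')\le-2^m$. Descend from $I'$, always passing to the child with the larger value of $c$. We
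reach a leaf $j$ through nodes on which $c\ge2$. Likewise we descend from $I''$ to a leaf $l$
through nodes on which $c\le-2$. Replacing $c$ by $c-e_j+e_l$ decreases $c(\cdot)^2$ on these nodes
and changes no other node, which contradicts minimality. It follows that
$|c(I')|,|c(I'')|\le|c(I)|+2^m$ at every node. Hence $|c_j|\le|\sum_i\bt_i|+m2^m$.

Let $u_{jl}$ be the longest gap between $x_j$ and $x_l$, with $u_{jj}=0$. The integral in
$\mathcal E$ equals a constant minus $\sum_{j,l}c_jc_l\ln\jb{u_{jl}}$, and
$\jb{u_{jl}}\asymp\jb{x_j-x_l}$. Thus, for bounded $k$,
\[
\mathcal E(\Re\bt+k)=\mathrm{const}-\ln\cS(x;\bt+k)+O(1),
\]
where the constant does not depend on $k$. By \eqref{ratio}, the inequalities
$\mathcal E(c)\le\mathcal E(c+e_j-e_l)$ show that $\bt+k$ is $1$-balanced.\qed

\section{Asymptotics for $D_n(f)$}\label{sec:as}

We may assume that $V_0=0$ and, after a rotation, that $|\theta_j|\le\pi-\pi/m$. Put
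$x_j=n\theta_j$. Let $p_V$ and $q_V$ be the Taylor polynomials of degree $\lfloor n/(m+1)\rfloor$
of $e^{-V_+(z)}$ and $e^{-V_-(1/z)}$. They approximate these functions on the closed disk, with all
derivatives, to within $O(n^{-\infty})$. We apply Proposition \ref{prop:id} with
\begin{equation}\label{pq}
p(z)=p_V(z)\prod_jp_{a_j}(z/z_j),\qquad q(z)=q_V(z)\prod_jp_{b_j}(zz_j).
\end{equation}
For $|\theta|\le\pi$ we have $|\theta-\theta_j|\le2\pi-\pi/m$, so Lemma \ref{lem:poly} applies to
each factor.

\subsection{The prefactor and the function $g_n$}

Expand the bilinear sum in \eqref{id} according to \eqref{pq}. The pair $(p_V,q_V)$ gives
$\sum kV_kV_{-k}+O(n^{-\infty})$. By \eqref{coef}, $k(\ln p_a)_k=a+O(k/n)$. So the pairs
$(p_V,p_{b_j})$ and $(p_{a_j},q_V)$ give $-b_jV_+(z_j)$ and $-a_jV_-(z_j)$, up to $O(1/n)$. The pair
$(p_{a_j},p_{b_l})$ is evaluated by Lemma \ref{lem:const} at $\theta=\theta_l-\theta_j$. Therefore
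\begin{equation}\label{step1}
D_n(f)=P_nZ\,\big(1+O(1/n)\big)\,F(K_n,g_n-1).
\end{equation}

Let $\omega(y)=\min_j\jb{y-x_j}$. By \eqref{La}, $g-1=O(\omega^{-\infty})$ where $\omega\ge2$, and
\[
|g(y)|\le C\prod_j\min(1,|y-x_j|)^{2\Re\al_j}.
\]
By \eqref{integr}, the negative exponents in this product have sum greater than $-1$. H\"older's
inequality then bounds the integral of $|g|$ over any unit interval, uniformly in $x$. Next,
$1-e^{i\theta}=-i\theta h(\theta)$ and \eqref{pa} give
\begin{equation}\label{gn}
g_n(y)=g(y)\exp\big(O(n^{-1}\omega(y)^{-\infty})\big),\qquad|y|\le\pi n .
\end{equation}
Set $g_n=1$ for $|y|>\pi n$, where $\omega\ge\pi n/m$. We conclude that, for every $N$,
\begin{equation}\label{step2}
\int_\R|g-1|\,\omega^Ndy=O(1),\qquad\int_\R|g_n-g|\,\omega^Ndy=O(1/n).
\end{equation}
This is the only estimate in which \eqref{integr} is used.

\subsection{The kernel. Proof of Theorem \ref{thm:main}}

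Partition $\R$ into sets $E_j$ such that $\omega(y)=\jb{y-x_j}$ on $E_j$. Set $K_n=K$ if one of the
variables lies outside $[-\pi n,\pi n]$. We claim that, with $U=\omega^N$ and $N$ large enough, for
$y\in E_j$ and $y'\in E_l$,
\begin{align}
|K(y,y')|&\le C\jb{x_j-x_l}^{\nu-1}U(y)U(y'),\label{K1}\\
|K_n(y,y')-K(y,y')|&\le Cn^{-1}\jb{x_j-x_l}^{\nu}U(y)U(y').\label{K2}
\end{align}

By \eqref{La}, $\Phi'$ is bounded and $\Im\Phi(y)=-\sum_i\Re\bt_i\ln\jb{y-x_i}+O(1)$. For
$y\in E_j$, the ratio $\jb{y-x_i}/\jb{x_j-x_i}$ lies between $1/\omega(y)$ and $\omega(y)$. Write
$\psi=\Phi(y)-\Phi(y')$. Then \eqref{bal} gives
\begin{equation}\label{Imphi}
e^{|\Im\psi|}\le C\jb{x_j-x_l}^{\nu}(\omega(y)\omega(y'))^{C}.
\end{equation}
Since $|K|\le Ce^{|\Im\psi|}/\jb{y-y'}$ and $\jb{x_j-x_l}\le\jb{y-y'}\omega(y)\omega(y')$, we obtain
\eqref{K1}.

By \eqref{pa}, $\Phi_n'-\Phi'=O(1/n)$ on $[-\pi n,\pi n]$. So for $|y|,|y'|\le(\pi-\frac\pi{2m})n$,
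\begin{equation}\label{sines}
\begin{gathered}
\sin(\Phi_n(y)-\Phi_n(y'))=\sin\psi+O\Big(\frac{|y-y'|}ne^{|\Im\psi|}\Big),\\
\frac1{2n\sin\frac{y-y'}{2n}}=\frac1{y-y'}+O\Big(\frac{|y-y'|}{n^2}\Big).
\end{gathered}
\end{equation}
Thus $K_n-K=O(e^{|\Im\psi|}/n)$, which gives \eqref{K2} in this region. Outside it,
$\omega(y)\omega(y')\ge\pi n/2m$. On the circle, $p^{\pm1}$ and $q^{\pm1}$ are $O(n^C)$, so
\eqref{CD} shows that $K_n=O(n^C)$ on $[-\pi n,\pi n]^2$. The same is true of $K$. Hence \eqref{K2}
holds everywhere once $N$ is increased.

Since $\jb{x_j-x_l}=O(n)$, the kernel $K_n$ also satisfies \eqref{K1}. As $\nu\le1$, Lemma
\ref{lem:had} and \eqref{step2} give
\[
F(K,g-1)=O(1),\qquad F(K_n,g_n-1)=F(K_n,g-1)+O(1/n).
\]
We now replace $K_n$ by $K$ on one block $E_j\times E_l$ at a time. All the intermediate kernels
satisfy \eqref{K1}. If $x_j=x_l$, the replacement changes $F$ by $O(1/n)$.

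If $x_j\ne x_l$, split the points at the longest gap between $x_j$ and $x_l$. Let $I$ be the set of
indices on the same side as $j$, and let $E_I=\bigcup_{i\in I}E_i$. The gap has length at least
$|x_j-x_l|/m$. So between $E_I$ and its complement the kernels are $O(\delta\,U(y)U(y'))$, where
$\delta=\jb{x_j-x_l}^{\nu-1}\le1$. Conjugate both kernels by the function equal to $\delta$ on $E_I$
and to $1$ elsewhere. They remain $O(U(y)U(y'))$, while their difference, which is supported in
$E_j\times E_l$, is multiplied by $\delta$. By Lemma \ref{lem:had} and \eqref{K2}, $F$ changes by
$O(n^{-1}\jb{x_j-x_l}^{2\nu-1})=O(\ep_n)$.

Thus $F(K_n,g_n-1)=F(K,g-1)+O(\ep_n)$. Together with \eqref{step1} and $|Z|\asymp\cS(x)$, this
proves Theorem \ref{thm:main}.\qed

\subsection{Proof of Theorems \ref{thm:tau} and \ref{thm:pos}}\label{sec:end}

For $x$ in a compact set, every $\bt$ is $0$-balanced with a suitable $C_0$. For $V=0$ and
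$\theta_j=x_j/n$ we have $P_n=n^{AB}(1+O(1/n))$. So by \eqref{main}, $n^{-AB}D_n(f)$ converges to
\eqref{tau} locally uniformly on $\R^m\times\cD$. Holomorphy, continuity and translation invariance
are inherited from $D_n(f)$.

Let $\al_j,i\bt_j\in\R$. Then $\nu(\bt)=0$, so $|\tau|\le C\cS$. For the lower bound take $V=0$.
Since $b_j=\bar a_j$, we have $q(1/z)=\overline{p(z)}$ on the circle, so $w>0$. By Heine's formula,
$F(K_n,g_n-1)=D_n(f)/D_n(w)$ is the expectation of $\prod_ig_n(y_i)$ in the $n$-point unitary
ensemble with weight $w$. The one-point density of this ensemble is
$K_n(y,y)=\Phi_n'(y)/\pi=O(1)$. Jensen's inequality gives
\[
F(K_n,g_n-1)\ge\exp\Big(-C\int|\ln g_n|\,dy\Big)\ge c>0 .
\]
The integral is bounded independently of $x$ by \eqref{La} and \eqref{gn}, because
$r,Y_a\in L^1(\R)$. Letting $n\to\infty$ for fixed $x$, we get $F(K,g-1)\ge c$. As $\tau$ is a limit
of positive numbers, $\tau\ge C^{-1}\cS$. This completes the proof of Theorem \ref{thm:tau}. Theorem
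\ref{thm:pos} follows from this lower bound and \eqref{main} with $\nu=0$.\qed

\section{Toeplitz determinant for general $\bt$. Proof of Theorem \ref{thm:BT}}\label{sec:BT}

We keep the setting of Section \ref{sec:as}, with $\nu=1$. Estimate \eqref{step2} remains valid,
since for large $\Delta$ only the points of one cluster are near any given unit interval. Note that
$\Delta\le2\pi n$.

Put $X_c=x_{j_c}$. Let $g^c,\Phi^c,K^c,Z_c$ be the objects \eqref{model} built from the points
$x_j-X_c$, $j\in I_c$, with the same $\chi,\varphi,M$. Let $F_c=F(K^c,g^c-1)$. The previous sections
apply to fewer than $m$ points, by setting the remaining $a_j,b_j$ equal to zero. Hence
$\tau_c(0)=Z_cF_c$.

\subsection{Localization}

For $j\in I_c$ and $l\in I_d$ with $c\ne d$, the behavior of \eqref{Q} at infinity gives
\[
n^{a_jb_l}h(\theta_l-\theta_j)^{-a_jb_l}e^{Q_{a_j,b_l}(x_l-x_j)}
=(1-\zeta_d/\zeta_c)^{-a_jb_l}\big(1+O(1/\Delta)\big).
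\]
Within a cluster, $h(\theta_l-\theta_j)=1+O(1/n)$ and $V_\pm(z_j)=V_\pm(\zeta_c)+O(1/n)$. So
$P_nZ=W_0\prod_cZ_c\,(1+O(1/\Delta))$. Since $|Z_c|\asymp1$, we get $|W_0|\asymp|P_n|\cS$, and
\eqref{step1} becomes
\begin{equation}\label{loc1}
D_n(f)=W_0\prod_cZ_c\cdot\big(F(K_n,g_n-1)+O(1/\Delta)\big).
\end{equation}

Consider the disjoint windows $y=X_c+s$, $|s|\le\Delta/4m$. They lie in the region
$|y|\le(\pi-\frac\pi{2m})n$. The integral of $|g_n-1|U^2$ over their complement is $O(1/\Delta)$.
Let $\phi_c=\Phi_n(X_c)-\Phi^c(0)$. In the $c$th window $\omega\asymp\jb s$, and \eqref{La},
\eqref{pa} give
\begin{equation}\label{loc2}
\begin{gathered}
g_n(X_c+s)=g^c(s)\exp\big(O(\Delta^{-1}\jb s^{-\infty})\big),\qquad
\Phi_n'(X_c+s)=(\Phi^c)'(s)+O(1/\Delta),\\
\Phi_n(X_c+s)=\phi_c+\Phi^c(s)+O(|s|/\Delta).
\end{gathered}
\end{equation}
Since $e^{2i\Phi_n(X_c)}=\zeta_c^nq(1/\zeta_c)/p(\zeta_c)$, they also give
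\begin{equation}\label{phase}
e^{2i\phi_c}=\zeta_c^n\,n^{B_c-A_c}e^{V_+(\zeta_c)-V_-(\zeta_c)}
\prod_{d\ne c}\frac{(1-\zeta_c/\zeta_d)^{A_d}}{(1-\zeta_d/\zeta_c)^{B_d}}\,\big(1+O(1/\Delta)\big).
\end{equation}
For $c\ne d$, define
\[
u_{cd}=\frac{e^{i(\phi_c-\phi_d)}}{4\pi in\sin\frac{X_c-X_d}{2n}} .
\]
The modulus of the denominator is comparable to $|X_c-X_d|$. By \eqref{Imphi} and
$\Phi_n'-\Phi'=O(1/n)$, we have $|e^{i(\phi_c-\phi_d)}|\le C\jb{X_c-X_d}$. Therefore
\begin{equation}\label{ubound}
|u_{cd}|\le C,\qquad
|u_{dc}u_{cd'}|\le\frac{C\jb{X_d-X_{d'}}}{|X_d-X_c|\,|X_c-X_{d'}|}\le\frac C\Delta .
\end{equation}

Take one copy of $\R$ for each cluster. Let $v=g^c-1$ on the $c$th copy. Let $\psi_c^\pm$ be equal
to $e^{\pm i\Phi^c}$ on that copy and to zero on the others. On the union of the copies, set
\[
\mathbf K=\bigoplus_cK^c+\sum_{c\ne d}u_{cd}\big(\psi_c^+\otimes\psi_d^-+\psi_d^-\otimes\psi_c^+\big).
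\]
On the windows, $K_n-\mathbf K=O(\Delta^{-1}\jb s^N\jb{s'}^N)$ for large $N$. Within one window this
follows as in \eqref{sines}, now using \eqref{loc2}. Between two windows, insert \eqref{loc2} in the
numerator of $K_n$, write the sine as a difference of exponentials, and replace $y-y'$ by $X_c-X_d$
in the denominator. Each of the two terms acquires a factor $1+O((|s|+|s'|)/\Delta)$, and
$u_{cd},u_{dc}$ are bounded. Lemma \ref{lem:had} now gives
\begin{equation}\label{loc3}
F(K_n,g_n-1)=F(\mathbf K,v)+O(1/\Delta).
\end{equation}

\subsection{Expansion of the finite rank part}

Let $\mathbf u$ be the symmetric matrix indexed by the pairs $(c,\pm)$ which has the entry $u_{cd}$
at $((c,+),(d,-))$ and at $((d,-),(c,+))$ for $c\ne d$, and zeros elsewhere. Suppose first that all
$F_c\ne0$. The formula for a finite rank perturbation of a Fredholm determinant gives
\begin{equation}\label{CB}
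F(\mathbf K,v)=\prod_cF_c\cdot\det(I+\mathbf H\mathbf u)
=\prod_cF_c\sum_{|\mathcal I|=|\mathcal J|}\det\mathbf H_{\mathcal I,\mathcal J}\,
\det\mathbf u_{\mathcal J,\mathcal I}.
\end{equation}
Here $\mathbf H=\bigoplus_cH_c$, and the $2\times2$ matrix $H_c$ is determined by the identity
\[
F\Big(K^c+\sum_{\epsilon,\epsilon'=\pm}\xi_{\epsilon\epsilon'}\,
\psi_c^\epsilon\otimes\psi_c^{\epsilon'},\ g^c-1\Big)=F_c\det(I+H_c\xi)
\]
for all $2\times2$ matrices $\xi$. The product of $F_c$ with any minor of $H_c$ is a coefficient of
this polynomial in $\xi$. These coefficients are defined also when $F_c=0$. By Lemma \ref{lem:had}
they are bounded, and they are holomorphic in $\bt$. Written in terms of them, \eqref{CB} holds
without the assumption $F_c\ne0$. Indeed, it holds with $\lambda v$ in place of $v$ for small
$\lambda$, and both sides are entire in $\lambda$. Let $F_c^\pm$ be the coefficient of
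$\xi_{\pm\pm}$.

A term of \eqref{CB} vanishes unless $\mathcal I$ and $\mathcal J$ contain equally many elements
from each cluster. Suppose that $(c,\epsilon)\in\mathcal J$ and $(c,-\epsilon)\in\mathcal I$ for
some $c$ and $\epsilon$. Then each monomial of $\det\mathbf u_{\mathcal J,\mathcal I}$ contains a
factor $u_{dc}u_{cd'}$, and the term is $O(1/\Delta)$ by \eqref{ubound}. In the remaining terms,
\[
\mathcal I=\mathcal J=(\cC_+\times\{+\})\cup(\cC_-\times\{-\})
\]
with disjoint sets $\cC_\pm\subset\cC$. Such a term vanishes unless $|\cC_+|=|\cC_-|=:\kappa$. Let
$k_c=\pm1$ on $\cC_\pm$ and $k_c=0$ elsewhere. By Cauchy's determinant formula,
\[
\det\mathbf u_{\mathcal I,\mathcal I}=(-1)^\kappa\Big(\det[u_{cd}]_{c\in\cC_+,\,d\in\cC_-}\Big)^2
=(2\pi n)^{-2\kappa}\prod_ce^{2ik_c\phi_c}\prod_{c\ne d}|\zeta_c-\zeta_d|^{k_ck_d}.
\]
By \eqref{phase} and \eqref{Wk}, the right side is $(2\pi)^{-2\kappa}(W_k/W_0)(1+O(1/\Delta))$. In
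particular, $W_k=O(|W_0|)$.

Combining this with \eqref{loc1} and \eqref{loc3}, we obtain \eqref{BT} with $\tau_c(\pm1)$ replaced
by
\[
\tilde\tau_c(\pm1)=Z_cF_c^\pm/2\pi .
\]
We refer to this as the provisional formula. The numbers $\tilde\tau_c(\pm1)$ depend on the
configuration only through the parameters and the relative positions $x_j-X_c$ in the cluster $I_c$.

\subsection{Identification of the coefficients}

Since $|\cC_+|=|\cC_-|$, it remains to prove that for $c\ne d$,
\begin{equation}\label{ident}
\tilde\tau_c(1)\,\tilde\tau_d(-1)=\tau_c(1)\,\tau_d(-1).
\end{equation}
Both sides are holomorphic in $\bt_{j_c}$. We take $a_*$ so large from the start that $\bt_{j_c}$
can vary in a disk which meets the line $\Re(\bt(I_d)-\bt(I_c))=1$, with room for shifts by $\pm1$.
It then suffices to prove \eqref{ident} on this line.

Consider the symbol $f$ with $V=0$ and only the two clusters $I_c,I_d$. Keep their relative
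positions fixed, take $\theta_{j_c}-\theta_{j_d}=1$, so that $\Delta=n$, and let $n\to\infty$. By
\eqref{Wk},
\[
\varpi_n:=W_{(1,-1)}/W_0=\mathrm{const}\cdot e^{in}\,n^{2\bt(I_d)-2\bt(I_c)-2}.
\]
This sequence has constant nonzero modulus, and it has no limit because
$\varpi_{n+1}/\varpi_n\to e^i$. Also, $W_{(-1,1)}$ and $W_{(2,-2)}$ are $O(n^{-4}|W_0|)$.

For $j\in I_c$ and $l\in I_d$ we have $\mu_j\asymp n^{\Re\bt(I_d)}$ and
$\mu_l\asymp n^{\Re\bt(I_c)}$. So both $\bt$ and $\bt'=\bt+e_{j_c}-e_{j_d}$ are $1$-balanced. The
provisional formula for $\bt$ gives
\[
D_n(f)/W_0=c_1+\varpi_n\,\tilde\tau_c(1)\tilde\tau_d(-1)+O(1/n),
\]
with $c_1$ independent of $n$. Let $f'$ and $W_k'$ correspond to $\bt'$. Then
$D_n(f)=(\zeta_c/\zeta_d)^nD_n(f')$ and $(\zeta_c/\zeta_d)^nW'_k=W_{k+(1,-1)}$. The coefficient of
$W_0'$ in the provisional formula for $\bt'$ is $\tau_c(1)\tau_d(-1)$. That formula therefore gives
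\[
D_n(f)/W_0=c_2+\varpi_n\,\tau_c(1)\tau_d(-1)+O(1/n),
\]
with $c_2$ independent of $n$. Subtract the two expansions. Since $\varpi_n$ has no limit, its
coefficients in them must agree. This proves \eqref{ident}, and with it Theorem \ref{thm:BT}.\qed

\end{document}
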